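\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Rn}{{\mathbb{R}^n}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}

\title[Evans--Krylov and Schauder type estimates without concavity]{A nonlocal Landis condition, and Evans--Krylov and Schauder type estimates without concavity for equations of variable orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a single barrier controls the interior regularity of a whole class of nonlocal equations in nondivergence form. Suppose that the Riesz kernel $|x|^{\tau-n}$ is a subsolution, away from its pole, for every operator in the class. Then $(-\Delta)^{\tau/2}u$ is locally bounded below for supersolutions, locally bounded for solutions of equations with measurable coefficients, and locally Lipschitz for solutions of Isaacs equations with Lipschitz data. The kernels need not be smooth, comparable to each other, or of the same order. For classes invariant under rotations and dilations the condition is also necessary for the first estimate, and it determines the optimal exponent in the weak Harnack inequality for the Caffarelli--Silvestre class. For radial kernels whose orders vary between $\sigma_1$ and $\sigma_2$, we obtain the optimal $C^{1+\sigma_1}$ regularity for Isaacs equations. Their solutions are therefore classical, without concavity, if $\sigma_2-\sigma_1<1$. This fails if $\sigma_2-\sigma_1>1$.
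\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is interior regularity with explicit exponents for nonlocal fully nonlinear equations that are neither concave nor of a fixed order. We first prove a maximum principle for a fractional Laplacian of the solution, which holds for merely measurable coefficients. From it we derive Evans--Krylov and Schauder type estimates for nonconcave equations. We then show that our structural assumption cannot be weakened, and identify the best exponent in the nonlocal weak Harnack inequality.

The equations come from the control of jump processes. A symmetric pure jump L\'evy process has the generator
\begin{equation} \label{eq:L}
Lu(x)=\int_\Rn \delta(u,x,y)\,\mu(dy), \qquad \delta(u,x,y)=u(x+y)+u(x-y)-2u(x),
\end{equation}
where $\mu$ is a symmetric measure on $\Rn\setminus\{0\}$ that integrates $\min\{1,|y|^2\}$. If $\mu(dy)=K(y)\,dy$, we call $K$ the kernel of $L$. When two opposing players choose the jump measure, the value of the game solves an Isaacs equation
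\begin{equation} \label{eq:Isaacs}
\inf_a\sup_b\,\big(L_{ab}u(x)+f_{ab}(x)\big)=0.
\end{equation}
With only the minimizing player, the equation is concave.

Most of the theory concerns the class $\LL_0(\sigma)$ of kernels with $\lambda\le|y|^{n+\sigma}K(y)\le\Lambda$. Caffarelli and Silvestre \cite{CS09} proved a weak Harnack inequality in $L^\varepsilon$ and a $C^\alpha$ estimate for this class. Solutions of \eqref{eq:Isaacs} with smooth data are $C^{1+\alpha}$, see \cite{CS09, Kri13}. The exponents $\varepsilon$ and $\alpha$ are small and not explicit. The weak Harnack inequality is also known in $L^1$, with a constant depending on $\sigma$, see \cite[Chapter 3]{FR24}. In divergence form it holds in $L^p$ for all $p<n/(n-\sigma)$, see \cite{DKP14}. To our knowledge, the optimal range in nondivergence form has not been determined before.

For concave equations, the $C^{\sigma+\alpha}$ estimate of Evans--Krylov type is due to Caffarelli and Silvestre \cite{CS11a}. Serra \cite{Ser15} extended it to rough kernels, and Schauder estimates were obtained in \cite{Ser15, JX16}. Without concavity, classical regularity comes from the $C^{1+\alpha}$ estimate when the order is at most slightly larger than one (see also \cite{BC14}), or from perturbation arguments in the spirit of \cite{CS11b}. For second order equations it is false in general \cite{NV07}.

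Kim and Lee \cite{KL21} carried the concave theory over to variable orders. Up to normalization, their class $\LL_0(\varphi)$ is given by $\lambda\le|y|^n\varphi(|y|)K(y)\le\Lambda$, where
\begin{equation} \label{eq:WS}
a^{-1}\Big(\frac Rr\Big)^{\sigma_1}\le\frac{\varphi(R)}{\varphi(r)}\le a\Big(\frac Rr\Big)^{\sigma_2}\quad\text{for } 0<r\le R
\end{equation}
with $a\ge1$ and $0<\sigma_1\le\sigma_2<2$. They prove a priori estimates in $C^{\varphi\psi}$ for moduli $\psi$ of small index. There the order varies with the scale, but all operators in the equation share one function $\varphi$, so the players cannot choose the order. Much less is known when they can. H\"older estimates with a small exponent were proved by Bass and Kassmann \cite{BK05} and Silvestre \cite{Sil06}. Cabr\'e, Dipierro and Valdinoci \cite{CDV22} obtained gradient and one-sided second derivative bounds for smooth solutions of convex equations built from fractional Laplacians of different orders.

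Our aim is to replace concavity and the common function $\varphi$ by one condition, which can be checked for each linear operator separately and which gives the exponent of regularity explicitly.

\subsection{The Landis condition}

For an operator \eqref{eq:L} we define its symbol and its size at scale $r$ by
\begin{equation*}
m_L(\xi)=2\int_\Rn(1-\cos y\cdot\xi)\,\mu(dy),\qquad \omega_L(r)=\int_\Rn\min\Big\{1,\frac{|y|^2}{r^2}\Big\}\,\mu(dy).
\end{equation*}
Throughout, $\LL$ is a class of such operators, normalized by
\begin{equation} \label{a:norm}
\kappa^{-1}\le\omega_L(1)\le\kappa\quad\text{for all } L\in\LL,
\end{equation}
and $\M^+=\sup_{L\in\LL}L$ and $\M^-=\inf_{L\in\LL}L$ are its extremal operators. For $\tau\in(0,2)$ we write
\begin{equation*}
\D=(-\Delta)^{\tau/2},\qquad \Phi_\tau(x)=|x|^{\tau-n}.
\end{equation*}
For a bounded function $u$, we understand $\D u$ as a distribution.

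\begin{definition} \label{def:Landis}
An operator $L$ satisfies the {\it Landis condition of order $\tau$} if there are a constant $k\ge0$ and a symmetric L\'evy measure $\tilde\mu$ such that
\begin{equation} \label{eq:Landis}
\frac{m_L(\xi)}{|\xi|^\tau}=k+2\int_\Rn(1-\cos y\cdot\xi)\,\tilde\mu(dy)\quad\text{for all }\xi\ne0.
\end{equation}
A class satisfies the condition if each of its members does.
\end{definition}

If $\tau<n$, which is automatic for $n\ge2$, this condition says exactly that
\begin{equation} \label{eq:barrier}
L\Phi_\tau\ge0\quad\text{a.e. in }\Rn\setminus\{0\},
\end{equation}
see Lemma \ref{lem:barrier}. For a second order operator $\operatorname{tr}(AD^2)$, the inequality \eqref{eq:barrier} reads $\operatorname{tr}A\le(n+2-\tau)\lambda_{\min}(A)$. Landis \cite{Lan98} proved a growth lemma under this hypothesis by using Riesz potentials as barriers. For second order equations it is a strong restriction on the ellipticity ratio. For nonlocal equations it is widely satisfied.

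\begin{proposition} \label{prop:examples}
The Landis condition of order $\tau$ holds in each of the following cases.
\begin{enumerate}[(i)]
\item The kernel $K$ is radial, and $|y|^{n+\tau}K(y)$ is nonincreasing in $|y|$.
\item $m_L(\xi)=\phi(|\xi|^2)$, where $t^{-\tau/2}\phi(t)$ is a Bernstein function.
\item $L\in\LL_0(\varphi)$ and $\tau\le c\lambda/\Lambda$, where $c=c(n,a,\sigma_1,\sigma_2)>0$.
\end{enumerate}
\end{proposition}

Case (i) contains, with $\tau=\sigma_1$, every kernel $|y|^{-n}/\varphi(|y|)$ for which \eqref{eq:WS} holds with $a=1$. It also contains the tempered, truncated and relativistic stable kernels. Cases (i) and (ii) cover all the examples of subordinate Brownian motions listed in \cite{KL21}.

A nonlinear operator $\I$ assigns a number $\I(v,x)$ to each $x\in B_1$ and each bounded Borel function $v$ that is $C^{1,1}$ at $x$. It is {\it elliptic with respect to $\LL$} if
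\begin{equation*}
\M^-(v-v')(x)\le\I(v,x)-\I(v',x)\le\M^+(v-v')(x).
\end{equation*}
Equations and inequalities for $\I$ and $\M^\pm$ are understood in the viscosity sense of \cite{CS09}: a test function is $C^2$ near the contact point and equals $u$ elsewhere. We write $C_b(\Rn)$ for the bounded continuous functions, $\|\cdot\|_\infty$ for the supremum norm on $\Rn$, and $C^\gamma_*$ for the H\"older--Zygmund space. The latter is the usual H\"older space $C^\gamma$ when $\gamma$ is not an integer.

\subsection{Main results}

Our first result concerns equations with measurable coefficients.

\begin{theorem} \label{thm:main}
Let $\LL$ satisfy the Landis condition of order $\tau$. If $u\in C_b(\Rn)$ and $\M^-u\le C_0$ in $B_1$, then
\begin{equation} \label{eq:main}
(-\Delta)^{\tau/2}u\ge-C\,\frac{\|u\|_\infty+C_0}{(1-|x|)^\tau}\quad\text{in }B_1.
\end{equation}
If also $\M^+u\ge-C_0$ in $B_1$, then
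\begin{equation} \label{eq:main2}
\|(-\Delta)^{\tau/2}u\|_{L^\infty(B_{1/2})}+\|u\|_{C_*^\tau(B_{1/2})}\le C\big(\|u\|_\infty+C_0\big).
\end{equation}
The constant $C$ depends only on $n$, $\tau$ and $\kappa$.
\end{theorem}

Thus, up to a controlled error, every supersolution of the nonlinear inequality is a supersolution of one fixed linear equation with constant coefficients. For $\tau>1$, \eqref{eq:main2} is a H\"older estimate for the gradient with no continuity of the coefficients.

We turn to nonlinear equations. Let $\psi$ be a concave modulus of continuity with $\psi(1)=1$, and let $C^\psi$ be the space of bounded functions whose modulus of continuity is at most a multiple of $\psi$. We assume that
\begin{equation} \label{a:data}
|\I(0,x)|\le C_0,\qquad |\I(v(\cdot+h),x)-\I(v,x+h)|\le C_0\psi(|h|)
\end{equation}
for $x,x+h\in B_1$. This holds for \eqref{eq:Isaacs} when $\|f_{ab}\|_{C^\psi(B_1)}\le C_0$. It also covers equations $\I_0u=f$ with $f\in C^\psi$ and any translation invariant elliptic operator $\I_0$. In order to subtract viscosity solutions we use the qualitative assumption
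\begin{equation} \label{a:small}
\lim_{r\to0}\,\sup_{L\in\LL}\int_{B_r}|y|^2\,\mu(dy)=0.
\end{equation}
No constant depends on the rate in \eqref{a:small}, so the estimates remain uniform as the orders approach two.

\begin{theorem} \label{thm:EK}
Let $\LL$ satisfy \eqref{a:small} and the Landis condition of order $\tau$. Let $\I$ be elliptic with respect to $\LL$ and satisfy \eqref{a:data}, and let $u\in C_b(\Rn)$ solve $\I(u,x)=0$ in $B_1$.
\begin{enumerate}[(i)]
\item If $u\in C^\psi(\Rn)$, then, with $C=C(n,\tau,\kappa)$,
\begin{equation*}
\|(-\Delta)^{\tau/2}u\|_{C^\psi(B_{1/2})}\le C\big(\|u\|_{C^\psi(\Rn)}+C_0\big).
\end{equation*}
In particular, $u\in C_*^{\tau+\alpha}$ in the interior when $\psi(r)=r^\alpha$ with $0<\alpha\le1$.
\item If $\psi(r)=r^\alpha$ with $0<\alpha\le1$ and the operators in $\LL$ have radial nonincreasing kernels, then, with $C=C(n,\tau,\kappa,\alpha)$,
\begin{equation*}
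\|u\|_{C_*^{\tau+\alpha}(B_{1/2})}\le C\big(\|u\|_\infty+C_0\big).
\end{equation*}
\end{enumerate}
\end{theorem}

The modulus $\psi$ is subject to neither a smallness nor a Dini condition. We call a solution {\it classical} if $Lu$ is locally H\"older continuous for every $L\in\LL$. Proposition \ref{prop:examples} (i) now gives an Evans--Krylov type theorem without concavity.

\begin{corollary} \label{cor:radial}
Let the operators in \eqref{eq:Isaacs} satisfy \eqref{a:norm} and have kernels $|y|^{-n}/\varphi_{ab}(|y|)$, where each $\varphi_{ab}$ satisfies \eqref{eq:WS} with constant $1$. Let the functions $f_{ab}$ be uniformly bounded and uniformly Lipschitz. Then every solution $u\in C_b(\Rn)$ in $B_1$ is locally in $C_*^{1+\sigma_1}$. It is classical if $\sigma_2-\sigma_1<1$, and in particular whenever $\sigma_1\ge1$.
\end{corollary}

The functions $\varphi_{ab}$ need not be comparable. We show in Section \ref{sec:counter} that the exponent $1+\sigma_1$ cannot be increased if $\sigma_2>\sigma_1$, and that there are nonclassical solutions if $\sigma_2-\sigma_1>1$.

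The next result allows the kernels, and hence the orders, to depend on $x$. Like the Schauder estimates of \cite{KL21}, it is an a priori estimate.

\begin{theorem} \label{thm:Schauder}
Let $\LL$ consist of operators with radial nonincreasing kernels and satisfy the Landis condition of order $\tau$. Let $0<\alpha\le1$ and $0<\beta<\min\{2,\tau+\alpha\}$. Consider \eqref{eq:Isaacs} with $\|f_{ab}\|_{C^{0,\alpha}(B_1)}\le C_0$ and with kernels $K_{ab}(x,\cdot)$ from $\LL$ such that
\begin{equation} \label{a:kernels}
\int_\Rn\min\{1,|y|^\beta\}\Big(K_{ab}(x,y)+\frac{|K_{ab}(x,y)-K_{ab}(x',y)|}{|x-x'|^\alpha}\Big)dy\le A_0
\end{equation}
for $x\ne x'$ in $B_1$. If $u\in C_b(\Rn)$ is locally in $C_*^{\tau+\alpha}$ in $B_1$ and solves the equation there pointwise, then
\begin{equation*}
\|u\|_{C_*^{\tau+\alpha}(B_{1/2})}\le C\big(\|u\|_\infty+C_0\big),\qquad C=C(n,\tau,\kappa,\alpha,\beta,A_0).
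\end{equation*}
\end{theorem}

Finally, we show that the Landis condition is necessary. We call $\LL$ {\it invariant} if every rotation and every dilation of an operator in $\LL$ is a positive multiple of an operator in $\LL$.

\begin{theorem} \label{thm:equiv}
Let $\LL$ be invariant and let $0<\tau<\min\{n,2\}$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\LL$ satisfies the Landis condition of order $\tau$.
\item There is $C$ such that \eqref{eq:main} holds whenever $u\in C_b(\Rn)$ and $\M^-u\le C_0$ in $B_1$.
\item There is $C$ such that, whenever $0\le u\in C_b(\Rn)$ and $\M^-u\le C_0$ in $B_1$,
\begin{equation} \label{eq:WH}
\sup_{t>0}\,t\,\big|\{u\ge t\}\cap B_{1/4}\big|^{1-\tau/n}\le C\Big(\inf_{B_{1/4}}u+C_0\Big).
\end{equation}
\end{enumerate}
The implications from (i) to (ii) and (iii) do not require invariance.
\end{theorem}

\begin{corollary} \label{cor:CS}
Let $\LL=\LL_0(\sigma)$ with $\sigma<n$, and let $\tau_*$ be the largest $\tau\in(0,\sigma]$ for which
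\begin{equation} \label{eq:taustar}
\int_\Rn\frac{\lambda\,\delta(\Phi_\tau,e_1,y)_+-\Lambda\,\delta(\Phi_\tau,e_1,y)_-}{|y|^{n+\sigma}}\,dy=0.
\end{equation}
The weak Harnack inequality $\|u\|_{L^p(B_{1/4})}\le C(\inf_{B_{1/4}}u+C_0)$ holds for nonnegative supersolutions if and only if $p<n/(n-\tau_*)$. Moreover, Theorem \ref{thm:main} and Theorem \ref{thm:EK} (i) hold with $\tau=\tau_*$.
\end{corollary}

The function $\Phi_{\tau_*}$ is the fundamental solution of $\M^-$ found by Felmer and Quaas \cite{FQ11}. For Isaacs equations in $\LL_0(\sigma)$ with Lipschitz data, globally Lipschitz solutions are therefore classical under the explicit condition $\tau_*>\sigma-1$. Our results for this class have two limitations. We do not remove concavity when $\tau_*\le\sigma-1$. Also, $\tau_*$ is optimal for supersolutions, but we do not claim that it is the best H\"older exponent for solutions.

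The idea of the proofs is that \eqref{eq:Landis} is a factorization $L=\tilde L\D$, where
\begin{equation*}
\tilde Lw(x)=\int_\Rn\delta(w,x,y)\,\tilde\mu(dy)-kw(x)
\end{equation*}
again obeys the maximum principle. The factor $\D$ is the same for all $L$. Hence $w=\D u$ solves an elliptic equation, however roughly $L$ depends on $x$. Taking a linear operator applied to $u$ as the new unknown is familiar from the work of Br\'ezis and Evans \cite{BE79} on two operators and of Silvestre \cite{Sil07} on the obstacle problem. Here there are two difficulties. First, $w$ is not controlled outside the domain, and we have no pointwise bounds on $\tilde\mu$. We deal with this by localizing the factorization, using only the size of the symbol. Second, for a viscosity solution $w$ is only a distribution. We deal with this by constructing test functions from a penalized obstacle problem for $\D$. We use no Aleksandrov--Bakelman--Pucci estimate; its integral form is in fact false for $\LL_0(\sigma)$, see \cite{JX26}.

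Section \ref{sec:prelim} collects the properties of the Landis condition and proves Proposition \ref{prop:examples}. Theorems \ref{thm:main}, \ref{thm:EK} and \ref{thm:Schauder} are proved in Sections \ref{sec:MP}, \ref{sec:EK} and \ref{sec:Schauder}. Section \ref{sec:WH} treats the weak Harnack inequality, and Section \ref{sec:counter} contains the counterexamples.

\section{Preliminaries} \label{sec:prelim}

We fix a radial function $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ in $B_1$, and set $\chi_r=\chi(\cdot/r)$. Unless stated otherwise, constants in this section depend only on $n$ and $\tau$.

\subsection{The quotient operator}

The first lemma shows that a definite part of $\tilde L$ consists of long jumps or killing, at every scale. It takes the place of ellipticity bounds.

\begin{lemma} \label{lem:size}
If $L$ satisfies \eqref{eq:Landis}, then for all $r>0$,
\begin{equation*}
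\tilde\omega(r):=k+\int_\Rn\min\Big\{1,\frac{|y|^2}{r^2}\Big\}\tilde\mu(dy)\le Cr^\tau\omega_L(r),\qquad k+\tilde\mu(\Rn\setminus B_r)\ge cr^\tau\omega_L(r).
\end{equation*}
\end{lemma}

\begin{proof}
The average of $1-\cos y\cdot\xi$ over $1<r|\xi|<2$ is comparable to $\min\{1,|y|^2/r^2\}$. Averaging \eqref{eq:Landis} over this annulus, we find
\begin{equation*}
c_1r^\tau\omega_L(r)\le\tilde\omega(r)\le C_1r^\tau\omega_L(r).
\end{equation*}
For $T\ge1$ we have $\omega_L(Tr)\ge T^{-2}\omega_L(r)$. Therefore
\begin{equation*}
k+\tilde\mu(\Rn\setminus B_r)\ge\tilde\omega(Tr)-T^{-2}\tilde\omega(r)\ge T^{-2}(c_1T^\tau-C_1)\,r^\tau\omega_L(r),
\end{equation*}
and we choose $T$ with $c_1T^\tau=2C_1$.
\end{proof}

For $\tau<n$ and $x\ne0$, the integral $L\Phi_\tau(x)$ is defined with values in $(-\infty,+\infty]$. Splitting $\mu$ into small jumps and a finite measure shows that $L\Phi_\tau$ is locally integrable in $\Rn\setminus\{0\}$.

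\begin{lemma} \label{lem:barrier}
If $\tau<n$, then \eqref{eq:Landis} is equivalent to \eqref{eq:barrier}.
\end{lemma}

\begin{proof}
For a Schwartz function $g$ we have $Lg\in L^1\cap L^\infty$. Hence $\langle T,g\rangle=\int\Phi_\tau Lg$ defines an even tempered distribution. It agrees with the function $L\Phi_\tau$ away from the origin, and $\hat T=-c_0m_L/|\xi|^\tau$ with $c_0>0$. If \eqref{eq:Landis} holds, then $T=2c_0\tilde\mu\ge0$ away from the origin.

Conversely, assume \eqref{eq:barrier} and let $\tilde\mu=(2c_0)^{-1}L\Phi_\tau\,dy$ on $\Rn\setminus\{0\}$. Since $|\hat T|\le C_L(|\xi|^{-\tau}+|\xi|^{2-\tau})$, we have $\langle T,|x|^2\chi_\varepsilon\rangle=O(\varepsilon^\tau)$. Testing $T$ with $|x|^2(\chi-\chi_\varepsilon)$ and letting $\varepsilon\to0$ gives $\int_{B_1}|y|^2\tilde\mu(dy)<\infty$. Since $\hat T\le0$, we have $\langle T,e^{-t|x|^2}\rangle\le0$, that is,
\begin{equation*}
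2c_0\int(1-\chi)e^{-t|y|^2}\,\tilde\mu(dy)\le-\langle T,\chi e^{-t|x|^2}\rangle.
\end{equation*}
Letting $t\to0$ shows that $\tilde\mu$ is finite near infinity. So $\tilde\mu$ is a L\'evy measure. The function
\begin{equation*}
\frac{m_L(\xi)}{|\xi|^\tau}-2\int(1-\cos y\cdot\xi)\,\tilde\mu(dy)
\end{equation*}
is the Fourier transform of a distribution supported at the origin, and hence a polynomial. It is even and $o(|\xi|^2)$ at infinity, so it is a constant $k$. Letting $\xi\to0$ gives $k\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
(i) We start with the kernel $K_1(y)=|y|^{-n-\tau}1_{\{|y|<1\}}$ and denote its symbol by $m_1$. Let
\begin{equation*}
P_r(y)=c_{n,\tau}\,\frac{r^\tau}{(|y|^2-r^2)^{\tau/2}|y|^n}\,1_{\{|y|>r\}}
\end{equation*}
and $G_r\ge0$ be the Poisson kernel and the Green function of $\D$ in $B_r$ with pole at the origin, see \cite{Buc16}. Both are radial, $\int P_r=1$ and $\int G_r=Cr^\tau$. The representation formula $v(0)=\int vP_r+\int G_r\D v$, applied to $v(y)=\cos y\cdot\xi$, gives
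\begin{equation*}
1-\hat P_r(\xi)=|\xi|^\tau\hat G_r(\xi).
\end{equation*}
The beta integral
\begin{equation*}
\int_1^s(r^2-1)^{\tau/2-1}(s^2-r^2)^{-\tau/2}\,\frac{dr}r=\frac{\pi}{2\sin(\pi\tau/2)}\,s^{-\tau},\qquad s>1,
\end{equation*}
shows that
\begin{equation*}
|y|^{-n-\tau}1_{\{|y|>1\}}=\int_1^\infty P_r(y)W(r)\,dr,\qquad W(r)=c\,r^{-1-\tau}(r^2-1)^{\tau/2-1}.
\end{equation*}
The symbol of this kernel is therefore $2|\xi|^\tau\hat g(\xi)$, where $g=\int_1^\infty G_rW(r)\,dr\ge0$. The function $g$ is integrable because $0<\tau<2$. It follows that $m_1(\xi)=|\xi|^\tau(C-2\hat g(\xi))$. Since $m_1(\xi)=O(|\xi|^2)$ near the origin, $C=2\hat g(0)$. Thus
\begin{equation*}
\frac{m_1(\xi)}{|\xi|^\tau}=2\int(1-\cos y\cdot\xi)\,g(y)\,dy.
\end{equation*}
By scaling, \eqref{eq:Landis} holds for $K_R=|y|^{-n-\tau}1_{\{|y|<R\}}$ for all $R>0$. It holds for $R=\infty$ with $\tilde\mu=0$. A kernel as in (i) has the form $K=\int_{(0,\infty]}K_R\,\pi(dR)$ with a measure $\pi\ge0$. Tonelli's theorem gives \eqref{eq:Landis} with a symmetric measure $\tilde\mu\ge0$. Averaging over $1<|\xi|<2$ shows that it is a L\'evy measure.

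(ii) A Bernstein function of $|\xi|^2$ has a L\'evy--Khintchine representation \cite{SSV12}. It has no quadratic part here, since $m_L/|\xi|^\tau=o(|\xi|^2)$.

(iii) Let $\tau\le1/2$ and $|x|=r$. By Taylor's formula for $|y|\le r/2$, and by positivity of $\Phi_\tau$ for $|y|>r/2$,
\begin{equation*}
\delta(\Phi_\tau,x,y)\ge\Phi_\tau(x-y)1_{B_{r/2}(x)}(y)-C(n)\,r^{\tau-n}\min\{1,|y|^2/r^2\}.
\end{equation*}
By \eqref{eq:WS}, we have $K\ge c\lambda r^{-n}/\varphi(r)$ in $B_{r/2}(x)$ and $\omega_L(r)\le C\Lambda/\varphi(r)$. Hence
\begin{equation*}
L\Phi_\tau(x)\ge\frac{r^{\tau-n}}{\varphi(r)}\Big(\frac{c\lambda}\tau-C\Lambda\Big),
\end{equation*}
with $c$ and $C$ depending only on $n$, $a$, $\sigma_1$ and $\sigma_2$. Lemma \ref{lem:barrier} completes the proof.
\end{proof}

\subsection{Linear estimates}

We use the standard interior regularity of $\D$, which is an elliptic pseudodifferential operator up to a smoothing term; see \cite[Chapter VI]{Ste93} and \cite[Chapter 1]{FR24}. If $v$ is bounded and $\gamma>\tau$, then $v$ is in $C_*^\gamma$ near a point if and only if $\D v$ is in $C_*^{\gamma-\tau}$ near that point. Moreover, for $0\le\alpha\le1$ and $1/2\le r<R\le1$,
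\begin{equation} \label{eq:linear}
\|v\|_{C_*^{\tau+\alpha}(B_r)}\le C(R-r)^{-N}\big(\|\D v\|_{C^{0,\alpha}(B_R)}+\|v\|_\infty\big).
\end{equation}
Here $C^{0,0}$ means $L^\infty$, and $C$ and $N$ depend on $n$, $\tau$ and $\alpha$.

For bounded exterior data we need the following estimate of the tails.

\begin{lemma} \label{lem:tail}
Let $L$ satisfy \eqref{a:norm} and have a radial nonincreasing kernel. If $g$ is bounded and vanishes in $B_{r+d}$, where $0<d\le1$, then
\begin{equation*}
\|Lg\|_{C^{0,1}(B_r)}\le C(n)\,\kappa\,d^{-3}\|g\|_\infty.
\end{equation*}
\end{lemma}

\begin{proof}
For $x\in B_r$ we have $Lg(x)=2\int_{|y|\ge d}g(x+y)K(y)\,dy$. The superlevel sets of $K$ are balls. For such a ball $B_\rho$ and $|h|\le d/4$, the part of $B_\rho\triangle(B_\rho+h)$ outside $B_d$ is empty if $\rho\le3d/4$. Otherwise its measure is at most $C\rho^{n-1}|h|\le C|h|d^{-1}|B_\rho\setminus B_{d/2}|$. Integrating over the levels gives
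\begin{equation*}
\int_{|y|\ge d}|K(y-h)-K(y)|\,dy\le C\frac{|h|}d\int_{|y|\ge d/2}K\,dy.
\end{equation*}
The last integral is at most $4\kappa d^{-2}$. This bounds both $Lg$ and its increments.
\end{proof}

\section{A maximum principle for the fractional Laplacian of a solution} \label{sec:MP}

In this section we prove Theorem \ref{thm:main}. We first show that the identity $L=\tilde L\D$ can be localized at any scale, with an error that involves only the supremum of the function.

\begin{lemma} \label{lem:local}
Let $L$ satisfy \eqref{eq:Landis}. Suppose that $v$ and $w=\D v$ belong to $C_b(\Rn)$ and are $C^2$ near the origin. Then, for all $r>0$,
\begin{equation*}
\big|Lv(0)-\tilde L(\chi_rw)(0)\big|\le C(n,\tau)\,\omega_L(r)\|v\|_\infty.
\end{equation*}
\end{lemma}

\begin{proof}
Condition \eqref{eq:Landis} is invariant under dilations, so we may take $r=1$. By mollification and dominated convergence, we may assume that $v$ is smooth with bounded derivatives.

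Fix a radial Schwartz function $\theta$ such that $\hat\theta$ has compact support and equals $1$ near the origin. Let $J$ be the Fourier multiplier with symbol $(1-\hat\theta)|\xi|^{-\tau}$. The function $g=\chi w$ belongs to $C_c^\infty$, and \eqref{eq:Landis} gives $LJg=\tilde L(g-\theta*g)$. Hence
\begin{equation} \label{eq:split}
Lv-\tilde Lg=Lv'-\tilde L(\theta*g),\qquad v'=v-J(\chi\D v).
\end{equation}
We have $\theta*g(x)=\int v\,\D\big(\chi\,\theta(x-\cdot)\big)$, and $\D$ maps $W^{2,1}$ into $L^1$. Thus $\|\theta*g\|_{C^2(\Rn)}\le C\|v\|_\infty$. By Lemma \ref{lem:size},
\begin{equation*}
|\tilde L(\theta*g)(0)|\le C\tilde\omega(1)\|v\|_\infty\le C\omega_L(1)\|v\|_\infty.
\end{equation*}
The same bound for $Lv'(0)$ will follow from
\begin{equation} \label{eq:vprime}
\|v'\|_\infty+\|v'\|_{C^2(B_{1/2})}\le C\|v\|_\infty,
\end{equation}
an estimate that does not involve $L$.

To prove \eqref{eq:vprime}, write $\D=\D_0+\D_1$, where $\D_0v=(\D\theta)*v$ and $\D_1$ has the symbol $(1-\hat\theta)|\xi|^\tau\in S^\tau_{1,0}$. All derivatives of $\D\theta$ are integrable, and so is the kernel of $J$. Therefore $\|J\chi\D_0v\|_{C^2(\Rn)}\le C\|v\|_\infty$. It remains to consider $Pv$, where $P=\mathrm{Id}-J\chi\D_1$. By the composition formula \cite[Chapter VI, \S3]{Ste93}, the symbol of $P$ is $1-\chi(x)$ modulo $S^{-1}_{1,0}$. Modulo $S^{-\infty}$, every further term in its expansion contains a derivative of $\chi$. Operators of negative order have uniformly integrable kernels \cite[Chapter VI, \S4]{Ste93}, so $P$ is bounded on $L^\infty$. For $\chi'\in C_c^\infty(B_1)$ the operator $\chi'P$ has order $-\infty$, so it maps $L^\infty$ into $C^2$. This proves \eqref{eq:vprime}.
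\end{proof}

The next lemma says that $Lv$ is very negative at a point where $\D v$ is large and almost maximal.

\begin{lemma} \label{lem:touch}
Let $1/4\le R\le1$ and $\Theta(x)=M(R^2-|x|^2)^{-\tau}$ with $M>0$. Let $v,\D v\in C_b(\Rn)$. Suppose that $\D v\le\Theta$ in $B_R$, with equality in a neighborhood of $x_0\in B_R$. There are constants $c_2$ and $C_2$, depending only on $n$ and $\tau$, such that if $M\ge C_2\|v\|_\infty$, then
\begin{equation*}
Lv(x_0)\le-c_2M\omega_L(1)
\end{equation*}
for every $L$ satisfying \eqref{eq:Landis}.
\end{lemma}

\begin{proof}
The function $v$ is smooth near $x_0$ because $\D v$ is. Put $d=R-|x_0|$, $w=\D v(x_0+\cdot)$ and $W=\Theta(x_0)$, so that $W\ge M(2d)^{-\tau}$. We have $|D^2\Theta|\le CWd^{-2}$ in $B_{d/2}(x_0)$. Let $r=\eta d$ with $\eta\le1/4$. Then
\begin{equation*}
\delta(\chi_rw,0,y)=\chi_r(y)\big(w(y)+w(-y)\big)-2W\le CWd^{-2}|y|^2\chi_r(y)-2W\big(1-\chi_r(y)\big).
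\end{equation*}
We apply Lemma \ref{lem:size} at the scale $2r$ and use $\omega_L(r)/4\le\omega_L(2r)\le\omega_L(r)$. This gives
\begin{equation*}
\tilde L(\chi_rw)(0)\le CW\eta^2\tilde\omega(2r)-W\big(k+\tilde\mu(\Rn\setminus B_{2r})\big)\le(C\eta^2-c)\,Wr^\tau\omega_L(r).
\end{equation*}
Fix $\eta=\eta(n,\tau)$ with $C\eta^2\le c/2$. Since $Wr^\tau\ge(\eta/2)^\tau M$, Lemma \ref{lem:local} yields
\begin{equation*}
Lv(x_0)\le\omega_L(r)\big(C\|v\|_\infty-2c_2M\big)
\end{equation*}
for some $c_2>0$. We take $C_2=C/c_2$ and use $\omega_L(r)\ge\omega_L(1)$.
\end{proof}

We now pass to viscosity subsolutions. The construction below is a penalization of the kind used by Lewy and Stampacchia \cite{LS69}.

\begin{proposition} \label{prop:sub}
Let $\LL$ satisfy the Landis condition of order $\tau$, and let $1/2\le R\le1$. If $u\in C_b(\Rn)$ and $\M^+u\ge-C_0$ in $B_R$, then
\begin{equation*}
\D u\le C(n,\tau,\kappa)\big(\|u\|_\infty+C_0\big)(R-|x|)^{-\tau}\quad\text{in }B_R.
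\end{equation*}
\end{proposition}

\begin{proof}
We may assume that $\|u\|_\infty\le1$ and $C_0\le1$. The sup-convolutions
\begin{equation*}
u^\varepsilon(x)=\sup_z\big(u(x+z)-|z|^2/\varepsilon\big)
\end{equation*}
are bounded by $1$, Lipschitz and semiconvex. They satisfy the same inequality in $B_{R-\sqrt{2\varepsilon}}$, and $\D u^\varepsilon\to\D u$ as distributions. So we may assume that $u$ is Lipschitz and semiconvex, and that $1/4\le R\le1$. Then $\delta(u,x,y)\ge-C_u\min\{1,|y|^2\}$. Hence there is a number $N_0\ge0$, depending on $u$, such that
\begin{equation} \label{eq:N0}
-c'_{n,\tau}\int_\Rn\frac{\delta(u,x,y)}{|y|^{n+\tau}}\,dy\le N_0\quad\text{for all }x\in\Rn,
\end{equation}
where $c'_{n,\tau}$ is the constant in the integral formula for $\D$.

Let $\Theta$ be as in Lemma \ref{lem:touch} with $M=\max\{2C_2,2\kappa/c_2\}$, and let $N=N_0+2$. Set $\Theta_N=\min\{\Theta,N\}$ in $B_R$ and $\Theta_N=N$ outside $B_R$. This function is positive, bounded and Lipschitz.

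{\it Step 1. A penalized problem.} For $j\ge N$ we solve
\begin{equation} \label{eq:penalty}
\D v+j(v-u)_+=\Theta_N\quad\text{in }\Rn.
\end{equation}
The operator $S_j=j(j+\D)^{-1}$ is convolution with a probability density, and these densities form an approximate identity as $j\to\infty$. Equation \eqref{eq:penalty} is satisfied by any bounded solution of
\begin{equation*}
v=S_j\big(\min\{v,u\}+\Theta_N/j\big).
\end{equation*}
The right-hand side is monotone in $v$. Starting from the constant $-1$, its iterates increase and stay below $2$. Their limit $v$ is a solution. It is continuous, being the convolution of an integrable function with a bounded one. Thus $v,\D v\in C_b(\Rn)$, and
\begin{equation} \label{eq:vbounds}
\|v\|_\infty\le2,\qquad v\le S_ju+N/j,\qquad \D v\le\Theta_N.
\end{equation}
In the open set $\{u>v\}$ we have $\D v=\Theta_N$. There $v$ is locally in $C_*^{1+\tau}$, so $\D v$ is given by its integral formula.

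{\it Step 2. We claim that $v\ge u$.} Suppose that $s=\sup(u-v)>0$. Let $\zeta(x)=\log(1+|x|^2)$, so that $\int|\delta(\zeta,x,y)||y|^{-n-\tau}dy$ is bounded uniformly in $x$. For small $\varepsilon>0$, the function $u-v-\varepsilon\zeta$ has a global maximum at a point $x_\varepsilon\in\{u>v\}$. At this point $\delta(v,x_\varepsilon,y)\ge\delta(u,x_\varepsilon,y)-\varepsilon\delta(\zeta,x_\varepsilon,y)$. By \eqref{eq:N0},
\begin{equation*}
\Theta_N(x_\varepsilon)=\D v(x_\varepsilon)\le N_0+C\varepsilon\le N-1.
\end{equation*}
So the points $x_\varepsilon$ stay in a compact subset of $B_R$. Any limit point $x_0$ satisfies $(u-v)(x_0)=s$ and $\Theta(x_0)\le N-1$.

It follows that $\D v=\Theta$ near $x_0$, while $\D v\le\Theta$ in $B_R$. Lemma \ref{lem:touch} and \eqref{a:norm} give $\M^+v(x_0)\le-2$. On the other hand, $v+s$ is smooth near $x_0$, lies above $u$ in $\Rn$, and touches $u$ at $x_0$. Hence $\M^+v(x_0)\ge-1$. This contradiction proves the claim.

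{\it Step 3.} By Step 2 and \eqref{eq:vbounds}, $u\le v\le S_ju+N/j$. Therefore $v\to u$ uniformly as $j\to\infty$. Passing to the limit in $\D v\le\Theta_N$ gives $\D u\le\Theta$ in $B_R$. The constant $M$ does not depend on $N_0$, so this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:sub} applied to $-u$ gives \eqref{eq:main}. If both inequalities hold, we apply it to $u$ as well. Then $\D u$ is a function bounded by $C(\|u\|_\infty+C_0)$ in $B_{3/4}$, and \eqref{eq:linear} with $\alpha=0$ gives \eqref{eq:main2}.
\end{proof}

\section{Evans--Krylov type estimates} \label{sec:EK}

We prove Theorem \ref{thm:EK} by applying Proposition \ref{prop:sub} to first order increments. These satisfy both extremal inequalities whether or not $\I$ is concave.

\begin{proof}[Proof of Theorem \ref{thm:EK} (i)]
For later use we prove the estimate in $B_r$ for a solution in $B_R$, where $1/2\le r<R\le1$. The constants may depend on $d=R-r$. Ellipticity and \eqref{a:data} give $\M^+u\ge-C_0$ and $\M^-u\le C_0$ in $B_R$. By Proposition \ref{prop:sub},
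\begin{equation} \label{eq:Dbounded}
|\D u|\le C(\|u\|_\infty+C_0)\quad\text{in }B_{r+d/2}.
\end{equation}

Let $u^\varepsilon$ and $u_\varepsilon=-(-u)^\varepsilon$ be the sup- and inf-convolutions of $u$. They converge uniformly to $u$. Put $\varepsilon'=\sqrt{2\varepsilon\|u\|_\infty}$. Translating test functions and using \eqref{a:data}, we obtain
\begin{equation} \label{eq:convolutions}
\I(u^\varepsilon,x)\ge-C_0\psi(\varepsilon'),\qquad\I(u_\varepsilon,x)\le C_0\psi(\varepsilon')\quad\text{in }B_{R-\varepsilon'}.
\end{equation}
Let $|h|\le d/4$, $\varepsilon'<d/4$ and $z=u^\varepsilon(\cdot+h)-u_\varepsilon$. We argue as in \cite[Section 5]{CS09}. Suppose that a $C^2$ function touches $z$ from above at $x\in B_{r+d/2}$. Since $u^\varepsilon(\cdot+h)$ and $-u_\varepsilon$ are semiconvex, both are $C^{1,1}$ at $x$. At a $C^{1,1}$ point, the inequalities \eqref{eq:convolutions} hold pointwise. Indeed, replacing the function by a touching paraboloid in a ball of radius $\rho$ changes $\I$ by at most a constant times $\sup_L\int_{B_\rho}|y|^2\mu(dy)$, which tends to zero by \eqref{a:small}. Therefore
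\begin{equation*}
\M^+z(x)\ge\I(u^\varepsilon(\cdot+h),x)-\I(u_\varepsilon,x)\ge-C_0\big(\psi(|h|)+2\psi(\varepsilon')\big).
\end{equation*}
So $z$ satisfies this inequality in $B_{r+d/2}$ in the viscosity sense. We apply Proposition \ref{prop:sub} to $z$ and let $\varepsilon\to0$. The result is
\begin{equation*}
\D u(\cdot+h)-\D u\le C\big(\|u\|_{C^\psi(\Rn)}+C_0\big)\psi(|h|)\quad\text{in }B_{r+d/4}.
\end{equation*}
This holds for all $|h|\le d/4$, and replacing $h$ by $-h$ gives the opposite inequality. Larger increments are controlled by \eqref{eq:Dbounded}, since $\psi(d/4)\ge d/4$. This proves the estimate. The last assertion follows from \eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EK} (ii)]
Put $E=\|u\|_\infty+C_0$. We claim that for $0<\gamma\le\alpha$ and $1/2\le r<R<1$,
\begin{equation} \label{eq:step}
\|u\|_{C_*^{\tau+\gamma}(B_r)}\le C\big(\|u\|_{C^{0,\gamma}(B_R)}+E\big),
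\end{equation}
where $C$ also depends on $\gamma$ and $d=R-r$. Let $\eta\in C_c^\infty(B_R)$ equal $1$ in $B_{r+3d/4}$, and let $g=(1-\eta)u$. The operator $\I'(v,x)=\I(v+g,x)$ is elliptic with respect to $\LL$, and $\I'(\eta u,x)=0$ in $B_{r+d/2}$. For $x,x+h\in B_{r+d/2}$,
\begin{equation*}
|\I'(v(\cdot+h),x)-\I'(v,x+h)|\le C_0|h|^\alpha+\sup_{L\in\LL}|Lg(x+h)-Lg(x)|.
\end{equation*}
By Lemma \ref{lem:tail}, $\I'$ satisfies \eqref{a:data} in $B_{r+d/2}$ with the modulus $|h|^\gamma$ and the constant $CE$. Part (i) bounds $\D(\eta u)$ in $C^{0,\gamma}(B_{r+d/4})$, and \eqref{eq:linear} gives \eqref{eq:step}.

By Proposition \ref{prop:sub} and \eqref{eq:linear}, $\|u\|_{C_*^\tau(B_{3/4})}\le CE$. We now apply \eqref{eq:step} with $\gamma=\min\{i\tau/2,\alpha\}$ for $i=1,\dots,\lceil2\alpha/\tau\rceil$, on radii decreasing from $3/4$ to $1/2$. Each step bounds the norm needed for the next one, and the last step is the assertion.
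\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:radial}]
The kernels are radial and nonincreasing, and Proposition \ref{prop:examples} (i) applies with $\tau=\sigma_1$. By \eqref{eq:WS} and \eqref{a:norm}, they are bounded by $C|y|^{-n-\sigma_2}$ in $B_1$. So \eqref{a:small} holds. The proof of Theorem \ref{thm:EK} (ii), which applies to any interior ball, shows that $u$ is locally in $C_*^{1+\sigma_1}$. If $\sigma_2<1+\sigma_1$, then for some $\varepsilon>0$ we have, locally and for small $y$,
\begin{equation*}
|\delta(u,x,y)-\delta(u,x',y)|\le C|x-x'|^\varepsilon|y|^{\sigma_2+\varepsilon}.
\end{equation*}
After a cutoff, this and Lemma \ref{lem:tail} show that the functions $L_{ab}u$ are locally H\"older continuous, uniformly in $a$ and $b$.
\end{proof}

\section{Schauder type estimates} \label{sec:Schauder}

Proposition \ref{prop:sub} already allows measurable coefficients, so there is no need to freeze them. The dependence of the kernels on $x$ enters as a term of lower order.

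\begin{proof}[Proof of Theorem \ref{thm:Schauder}]
Condition \eqref{a:kernels} remains true if $\beta$ is increased. We may therefore assume that $\alpha<\beta<\min\{2,\tau+\alpha\}$ and $\beta\ne1$. Let $1/2\le r<R\le3/4$ and set
\begin{equation*}
d=R-r,\qquad E=\|u\|_\infty+C_0,\qquad Q=\|u\|_{C^\beta(B_R)}+E.
\end{equation*}
Below, $N$ denotes exponents that depend only on $n$, $\tau$, $\alpha$ and $\beta$.

Let $x\in B_{r+d/2}$ and $|h|\le d/8$. Then $|\delta(u,x+h,y)|\le Cd^{-2}Q\min\{1,|y|^\beta\}$. In the equation at $x+h$, we replace $K_{ab}(x+h,\cdot)$ by $K_{ab}(x,\cdot)$ and $f_{ab}(x+h)$ by $f_{ab}(x)$. By \eqref{a:kernels}, the error is at most $Cd^{-2}Q|h|^\alpha$. Subtracting the equation at $x$ gives
\begin{equation*}
\M^+\big(u(\cdot+h)-u\big)(x)\ge-Cd^{-2}Q|h|^\alpha,\qquad \M^-\big(u(\cdot+h)-u\big)(x)\le Cd^{-2}Q|h|^\alpha.
\end{equation*}
Let $\eta\in C_c^\infty(B_R)$ satisfy $0\le\eta\le1$, $\eta=1$ in $B_{r+3d/4}$ and $|\nabla\eta|\le C/d$. Put $v=\eta u$ and $z=v(\cdot+h)-v$. By Lemma \ref{lem:tail}, $z$ satisfies the same two inequalities in $B_{r+d/2}$ with $d^{-3}$ in place of $d^{-2}$. They hold pointwise, and hence in the viscosity sense. Also $\|z\|_\infty\le Cd^{-1}Q|h|^\alpha$. In the same way, $\M^+v\ge-Cd^{-3}E$ and $\M^-v\le Cd^{-3}E$ in $B_{r+d/2}$. Proposition \ref{prop:sub}, applied to $\pm z$ and $\pm v$, gives
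\begin{equation*}
\|\D v\|_{C^{0,\alpha}(B_{r+d/4})}\le Cd^{-N}Q.
\end{equation*}
By \eqref{eq:linear}, $\|u\|_{C_*^{\tau+\alpha}(B_r)}\le Cd^{-N}Q$. Since $\beta<\tau+\alpha$, interpolation yields
\begin{equation*}
\|u\|_{C_*^{\tau+\alpha}(B_r)}\le\frac12\|u\|_{C_*^{\tau+\alpha}(B_R)}+C(R-r)^{-N}E.
\end{equation*}
The norm on $B_{3/4}$ is finite by assumption. The iteration lemma \cite[Lemma 6.1]{Giu03} removes the first term on the right.
\end{proof}

\section{The weak Harnack inequality and necessity of the Landis condition} \label{sec:WH}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
That (i) implies (ii) is Theorem \ref{thm:main}.

To show that (i) implies (iii), we adapt the potential argument of Landis \cite{Lan98}. Let $F=\{u\ge t\}\cap\overline{B_{1/4}}$, and assume $|F|>0$. By rearrangement, there is $c=c(n,\tau)>0$ such that
\begin{equation*}
V(x)=c|F|^{-\tau/n}\int_F\Phi_\tau(x-z)\,dz\le1\quad\text{in }\Rn.
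\end{equation*}
The function $V$ is continuous and is smooth outside $F$. By \eqref{eq:barrier}, $LV\ge0$ outside $F$ for all $L\in\LL$. With $q=c|F|^{1-\tau/n}$, we have
\begin{equation*}
V\le q\,(4/3)^{n-\tau}\quad\text{outside }B_1,\qquad V\ge q\,2^{n-\tau}\quad\text{in }B_{1/4}.
\end{equation*}
The function $b(x)=\min\{|x|^2,9\}-9$ satisfies $\delta(b,x,y)\ge2\min\{1,|y|^2\}$ for $x\in B_1$. Hence $Lb\ge2/\kappa$ in $B_1$. For $C_1>C_0$, put
\begin{equation*}
\underline u=t\big(V-q\,(4/3)^{n-\tau}\big)+\kappa C_1b.
\end{equation*}
Then $\underline u\le u$ on $F$ and outside $B_1$, and $\M^-\underline u\ge2C_1>C_0$ in $B_1\setminus F$. A positive maximum of $\underline u-u$ would contradict $\M^-u\le C_0$. So $\underline u\le u$, and
\begin{equation*}
\inf_{B_{1/4}}u\ge tq\big(2^{n-\tau}-(4/3)^{n-\tau}\big)-9\kappa C_1.
\end{equation*}
Letting $C_1\to C_0$ gives \eqref{eq:WH}.

Now suppose that (i) fails. By Lemma \ref{lem:barrier}, there are $L\in\LL$ and $0\le g\in C_c^\infty(\Rn\setminus\{0\})$ with $\int\Phi_\tau Lg<0$. This integral is continuous in $\tau$, so it is still negative for some $\tau'\in(0,\tau)$. Hence $L\Phi_{\tau'}<0$ at some point. By invariance, $\M^-\Phi_{\tau'}<0$ at every point of $\Rn\setminus\{0\}$. The functions
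\begin{equation} \label{eq:truncation}
U_\varepsilon(x)=\min\{1,\Phi_{\tau'}(x/\varepsilon)\}
\end{equation}
therefore satisfy $\M^-U_\varepsilon\le0$ in $\Rn$. For $u=U_\varepsilon$ with small $\varepsilon$, the left-hand side of \eqref{eq:WH} is at least $c\varepsilon^{n-\tau}$, while $\inf_{B_{1/4}}U_\varepsilon=(4\varepsilon)^{n-\tau'}$. Since $\tau'<\tau$, (iii) fails.

The Fourier transform of $\D\Phi_{\tau'}$ is a positive multiple of $|\xi|^{\tau-\tau'}$. So $\D\Phi_{\tau'}=-c|x|^{\tau'-\tau-n}$ away from the origin, with $c>0$. Since $\Phi_{\tau'}-U_1$ is integrable and has compact support,
\begin{equation*}
\D U_1(x)=-c|x|^{\tau'-\tau-n}+O(|x|^{-\tau-n})\quad\text{as }|x|\to\infty.
\end{equation*}
Choose $x_0$ with $|x_0|>1$ and $\D U_1(x_0)<0$. Then $\D U_\varepsilon(\varepsilon x_0)=\varepsilon^{-\tau}\D U_1(x_0)\to-\infty$ as $\varepsilon\to0$, although $\|U_\varepsilon\|_\infty=1$. Thus (ii) fails.
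\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CS}]
The integral in \eqref{eq:taustar} equals $\M^-\Phi_\tau(e_1)$ and is continuous in $\tau\in(0,n)$. It is positive for small $\tau$ by the proof of Proposition \ref{prop:examples} (iii). It is nonpositive for $\tau=\sigma$, because $(-\Delta)^{\sigma/2}\Phi_\sigma=0$ away from the origin. So $\tau_*$ exists. By invariance, $\M^-\Phi_{\tau_*}=0$ in $\Rn\setminus\{0\}$, and the Landis condition of order $\tau_*$ holds. The weak type estimate \eqref{eq:WH} gives the inequality in $L^p$ for $p<n/(n-\tau_*)$.

For the converse, the functions $\min\{N,\Phi_{\tau_*}\}$ are supersolutions, and their infima over $B_{1/4}$ are bounded independently of $N$. Their norms in $L^p(B_{1/4})$ tend to infinity with $N$ if $p\ge n/(n-\tau_*)$.
\end{proof}

\section{Counterexamples to higher regularity} \label{sec:counter}

We show that Corollary \ref{cor:radial} is sharp, already for equations with two or three fractional Laplacians. The example is built from the one-dimensional profile in the fractional obstacle problem \cite{Sil07}. It suffices to work in dimension one, since a function of $x_1$ gives an example in every dimension.

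Let $0<\sigma_1<\sigma<2$, and put
\begin{equation*}
s=\frac{\sigma-\sigma_1}2\in(0,1),\qquad \gamma=1+\sigma_1+s>\sigma.
\end{equation*}
Let $w(x)=\chi_2(x)\,x_+^{1+s}$ and $u=Jw$, where $J$ is the operator from the proof of Lemma \ref{lem:local} with $\tau=\sigma_1$. Then $u\in C_*^\gamma(\mathbb R)$ and $(-\Delta)^{\sigma_1/2}u=w-\theta*w$. Since $w$ is no better than $C^{1+s}$ at the origin,
\begin{equation} \label{eq:exact}
u\notin C_*^{\gamma'}\quad\text{near the origin, for any }\gamma'>\gamma.
\end{equation}

The function $x_+^s$ is annihilated by $(-\Delta)^s$ on $(0,\infty)$. On $(-\infty,0)$ we have $(-\Delta)^sx_+^s=-c|x|^{-s}$ with $c>0$. By homogeneity there is no term supported at the origin. In $(-2,2)$ we have $w'=(1+s)x_+^s$. Integrating once shows that $(-\Delta)^sw-c'x_-^{1-s}$ is smooth in $(-2,2)$ for some $c'>0$. Hence there are smooth functions $f_1$ and $f_2$ on $(-2,2)$ such that
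\begin{equation*}
(-\Delta)^{\sigma_1/2}u-f_1=x_+^{1+s},\qquad(-\Delta)^{\sigma/2}u-f_2=c'x_-^{1-s}.
\end{equation*}
Both right-hand sides are nonnegative, and at each point one of them vanishes. Thus
\begin{equation} \label{eq:two}
\I(u,x):=\max\big\{-(-\Delta)^{\sigma_1/2}u+f_1,\ -(-\Delta)^{\sigma/2}u+f_2\big\}=0\quad\text{in }(-2,2).
\end{equation}

Suppose that $\sigma_2>\sigma_1$. Letting $\sigma$ decrease to $\sigma_1$ in \eqref{eq:exact}, we see that the exponent $1+\sigma_1$ in Corollary \ref{cor:radial} cannot be replaced by a larger one. The difference quotients $(u(\cdot+h)-u)/h$ are uniformly bounded, and they satisfy both extremal inequalities with uniformly bounded right-hand sides. So the exponent $\sigma_1$ in \eqref{eq:main2} is also optimal for this class.

Finally, suppose that $1+\sigma_1<\sigma_2<2$, and choose $\sigma$ so close to $\sigma_1$ that $\gamma<\sigma_2$. The function $w-\theta*w$ is bounded and semiconvex. Hence
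\begin{equation*}
(-\Delta)^{\sigma_2/2}u=(-\Delta)^{(\sigma_2-\sigma_1)/2}(w-\theta*w)\le N
\end{equation*}
for some constant $N$. This holds in the sense of distributions and, by mollification, in the viscosity sense. Together with \eqref{eq:two}, it shows that $u$ is a viscosity solution of the Isaacs equation
\begin{equation*}
\min\big\{\I(u,x),\ -(-\Delta)^{\sigma_2/2}u+N\big\}=0\quad\text{in }(-1,1).
\end{equation*}
If $(-\Delta)^{\sigma_2/2}u$ were bounded near the origin, then $u$ would be in $C_*^{\sigma_2}$ there, contrary to \eqref{eq:exact}. So this solution is not classical.

\end{document}
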